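# Bounded independence fools threshold functions of high degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kane proved that $O_d(\epsilon^{-2^{O(d)}})$-wise independent Gaussians fool degree-$d$ polynomial threshold functions (PTFs), and conjectured that $O(d^2/\epsilon^2)$ suffices. We prove the conjecture up to a factor $\log^2(2d)$. On the Boolean cube we show that $O(d^2\epsilon^{-2}\log^3(2W/\epsilon))$-wise independence fools degree-$d$ PTFs of weight $W$. Consequently, polylogarithmic independence fools majorities of $\mathrm{AC}^0$ circuits with constant error. For arbitrary real weights we obtain $2^{O(d)}\tilde O(\epsilon^{-2})$.

## 1. Results

Let $U$ be uniform on $\{\pm1\}^n$ and let $G$ be a standard Gaussian vector. For a random vector $X$, write
$$\Delta(f)=|\mathbb Ef(X)-\mathbb Ef(U)|,$$
with $G$ replacing $U$ in the Gaussian setting. Throughout, $d\ge1$, $0<\epsilon\le 1/2$, $\operatorname{sgn}0=1$, and $C,c$ denote positive absolute constants.

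### Previous results

These are the best results known to me. Citations are from memory.

**Bounded independence.** On the cube, $\tilde O(\epsilon^{-2})$-wise independence suffices for $d=1$ (Diakonikolas–Gopalan–Jaiswal–Servedio–Viola, 2009), and $\tilde O(\epsilon^{-9})$ suffices for $d=2$ (Diakonikolas–Kane–Nelson, 2010). Kane's source paper proves $O_d(\epsilon^{-2^{O(d)}})$ for Gaussians and sketches the Boolean analogue. In every general bound I know, the exponent of $1/\epsilon$ grows with $d$.

**Special generators for PTFs.** In Gaussian space, seed length $(d/\epsilon)^{O(1)}\log n$ is known (O'Donnell–Servedio–Tan with Kane; Kelley–Meka). Those results do not apply to arbitrary $k$-wise independent distributions. On the cube, Meka–Zuckerman obtain $2^{O(d)}\epsilon^{-8d-3}\log n$, and Kane (2012) obtains $O_{d,\alpha}(\epsilon^{-11-\alpha}\log n)$ for each $\alpha>0$. These Boolean bounds are trivial once $d\ge C\log n$, even for small coefficients.

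**Circuits.** Polylogarithmic independence fools DNFs (Bazzi; Razborov) and $\mathrm{AC}^0$ (Braverman). With a majority gate on top, the best seed length for size $s$ was $2^{O(\sqrt{\log s})}+\operatorname{polylog}(1/\epsilon)$ (Servedio–Tan, 2018, following Luby–Veličković–Wigderson and Viola).

### New results

In the first three statements, $X$ is any $k$-wise independent vector of uniform signs.

**Theorem 1.** Let $p:\{\pm1\}^n\to\mathbb Z$ have degree at most $d$, with $|p|\le W$ for some $W\ge1$. Then $\Delta(\operatorname{sgn}p)\le\epsilon$ whenever
$$k\ge C\,\frac{d^2}{\epsilon^2}\log^3\frac{2W}{\epsilon}.$$

Such an $X$ can be sampled with $O(k\log n)$ random bits. This gives seed length $\operatorname{poly}(d,\log W,1/\epsilon)\log n$.

**Corollary 2.** Let $f=\operatorname{sgn}(w_0+\sum_{i=1}^s w_iA_i)$, where the $w_i$ are integers with $|w_i|\le s$, and the $A_i$ are $\mathrm{AC}^0$ circuits of depth $h$ with at most $s$ wires. Then $\Delta(f)\le\epsilon$ for
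$$k=(C\log(s/\epsilon))^{O(h)}\,\epsilon^{-2}.$$

For constant depth and error, the seed length therefore drops from $2^{O(\sqrt{\log s})}$ to $\operatorname{polylog}(s)\cdot\log n$.

**Theorem 3.** For every real polynomial $p$ of degree at most $d$ on the cube, $\Delta(\operatorname{sgn}p)\le\epsilon$ for
$$k=\big(2^{O(d)}+O(d^8\log^3(1/\epsilon))\big)\,\epsilon^{-2}.$$

**Theorem 4.** Suppose $X\in\mathbb R^n$ has the same moments as $G$ up to total degree
$$k\ge C\,\frac{d^2\log^2(2d)}{\epsilon^2}.$$
Then $\Delta(\operatorname{sgn}p)\le\epsilon$ for every real polynomial $p$ of degree at most $d$. In particular, this holds for $k$-wise independent Gaussians.

Section 6 shows that $\Omega(d^2/\epsilon^2)$ is necessary in Theorems 3 and 4. I do not remove the factor $\log^2(2d)$ in Theorem 4, or the factor $2^{O(d)}$ for unrestricted Boolean weights.

### Method and credit

Suppose $\mathbb E(1-qr)^2$ is small for a low-degree polynomial $r$. This is a statement about moments, so it also holds under $X$. It follows that every bounded rational function with denominator $q$ is fooled. The sign function is an integral of such functions. The main task is therefore to divide by a polynomial.

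Several ingredients have precedents:

- Squaring an error polynomial follows Bazzi, Razborov and Braverman.
- Rational approximation of the sign follows Newman and Beigel–Reingold–Spielman.
- Dimension counting goes back to Smolensky and Aspnes–Beigel–Furst–Rudich. I also recall, but cannot verify, a recent announcement using weighted polynomial spaces for the Gotsman–Linial problem. It suggested trying such spaces, but no result from it is used.
- Deducing anticoncentration from sensitivity follows Kane and Meka–Nguyen–Vu.
- Section 5 uses Kane's rotation argument, the comparison of all derivatives (Kane; O'Donnell–Servedio–Tan; Kelley–Meka), finite propagation speed (Cheeger–Gromov–Taylor), and Ingham's sinc products.

On the cube, $\chi_S=\prod_{i\in S}x_i$ and $\hat g(S)=\mathbb E[g\chi_S]$. Norms and unlabelled expectations refer to $U$, or to $G$ in Section 5. We use hypercontractivity and the Paley–Zygmund inequality:
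$$\|g\|_u^2\le\sum_T(u-1)^{|T|}\hat g(T)^2\quad(u\ge2),\qquad
\Pr\big[|Z|\ge\tfrac12\|Z\|_2\big]\ge\frac9{16}\frac{\|Z\|_2^4}{\|Z\|_4^4}.$$

## 2. Division on the cube

**Lemma 5 (division lemma).** Let $q$ have degree at most $d$ and no zeros on the cube, and let $\gamma>0$. There is a function $\psi:\{\pm1\}^n\to[0,1]$ with $\mathbb E\psi=e^{-2\gamma d}$ such that, for every $a$ of degree at most $d$, the function $f=a/q$ satisfies
$$\sum_T(\cosh\gamma)^{|T|}\,\widehat{\psi f}(T)^2\le\mathbb E[\psi f^2].\tag{1}$$

*Proof.* Let $V_\ell$ be the space of functions of degree at most $\ell$. It is zero for $\ell<0$ and contains all functions for $\ell\ge n$. Since $q$ has no zeros, the subspace $qV_{\ell-d}\subseteq V_\ell$ has dimension $\dim V_{\ell-d}$.

Let $P_\ell$ be the orthogonal projection onto this subspace. Choose an orthonormal basis $(e_j)$ of the subspace and put $K_\ell=\sum_je_j^2$. Expanding the $e_j$ in characters gives
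$$K_\ell=\sum_{|S|\le\ell}\chi_S\,P_\ell\chi_S=\sum_{|S|\le\ell}(P_\ell\chi_S)^2.\tag{2}$$

The pointwise sum of squares of an orthonormal basis of $V_\ell$ does not depend on the basis. For the characters it equals $\dim V_\ell$. Extending $(e_j)$ to such a basis shows that
$$0\le K_\ell\le\dim V_\ell,\qquad \mathbb EK_\ell=\dim V_{\ell-d}.$$

Put $t=e^{-2\gamma}$ and $w_\ell=(1-t)t^\ell(1+t)^{-n}$ for $\ell\ge0$. Then
$$\sum_{\ell\ge0}w_\ell\dim V_\ell=(1+t)^{-n}\sum_St^{|S|}=1.$$
Hence $\psi=\sum_\ell w_\ell K_\ell$ takes values in $[0,1]$, and $\mathbb E\psi=\sum_\ell w_\ell\dim V_{\ell-d}=t^d$.

Choose a random pair $(\ell,S)$, giving each pair with $|S|\le\ell$ probability $w_\ell$. Define
$$u_{\ell,S}=f\,P_\ell\chi_S\in aV_{\ell-d}\subseteq V_\ell.$$
By (2),
$$\psi f=\mathbb E_{\ell,S}[\chi_Su_{\ell,S}],\qquad \mathbb E_{\ell,S}\|u_{\ell,S}\|_2^2=\mathbb E[\psi f^2].$$

Thus $\widehat{\psi f}(T)=\mathbb E_{\ell,S}\,\hat u_{\ell,S}(S\triangle T)$. The coefficient on the right vanishes unless $|S\triangle T|\le\ell$. This event has probability
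$$(1+t)^{-n}\sum_St^{\max(|S|,|S\triangle T|)}
\le(1+t)^{-n}\sum_St^{(|S|+|S\triangle T|)/2}
=\Big(\frac{2\sqrt t}{1+t}\Big)^{|T|}.$$
The last expression equals $(\cosh\gamma)^{-|T|}$. By Cauchy–Schwarz,
$$(\cosh\gamma)^{|T|}\,\widehat{\psi f}(T)^2\le\mathbb E_{\ell,S}\,\hat u_{\ell,S}(S\triangle T)^2.$$
Sum over $T$ and apply Parseval. ∎

**Lemma 6 (rational functions are fooled).** Let $a,q$ have degree at most $d$, with $q$ nowhere zero and $|a|\le|q|$ on the cube. For $0<\eta\le1/2$, put
$$R=\|1/q\|_\infty\cdot\min\big\{\|q\|_\infty,\ (d/\eta)^d\|q\|_2\big\}.$$
If $k\ge C(d/\eta)^2\log(R/\eta)$, then $\Delta(a/q)\le2\eta$.

*Proof.* Apply Lemma 5 with $\gamma=\eta/(8d)$. Then $\|1-\psi\|_2^2\le\mathbb E(1-\psi)\le\eta/4$.

Write $\psi/q=r+z$, where $r$ is the Fourier truncation to degree $m$. Inequality (1), with numerator $1$, gives
$$\|qz\|_2\le\|q\|_\infty\|1/q\|_\infty(\cosh\gamma)^{-m/2}.$$

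For a second bound, let $b=\sqrt{\cosh\gamma}$. Hypercontractivity and (1) give $\|z\|_{1+b}\le b^{-m/2}\|1/q\|_\infty$. Apply Hölder with $v=2(b+1)/(b-1)=O(\gamma^{-2})$, and then hypercontractivity to $q$:
$$\|qz\|_2\le\|q\|_v\|z\|_{1+b}\le(C/\gamma)^d\|q\|_2\|1/q\|_\infty\,b^{-m/2}.$$

By the better of these bounds, some $m=O(\gamma^{-2}\log(R/\eta))$ makes $\|qz\|_2\le\sqrt\eta/2$. Since $1-qr=(1-\psi)+qz$, we get
$$\mathbb E(1-qr)^2\le\eta.$$
Finally,
$$\frac aq=a(2r-qr^2)+\frac aq(1-qr)^2.$$
For $k\ge2m+2d$, the first term has the same expectation under $X$ and $U$. The second is bounded in absolute value by $(1-qr)^2$, whose expectation is at most $\eta$ under both. ∎

## 3. Thresholds and circuits

**Proposition 7.** Let $p$ have degree at most $d$ and $\|p\|_2\le1$. Let $0<\tau\le1/2$ and $L=\log(1/(\epsilon\tau))$. If
$$k\ge Cd^2L^2\epsilon^{-2}\big(L+d\log(dL/\epsilon)\big),$$
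then
$$\Delta(\operatorname{sgn}p)\le C\epsilon+4\Pr[|p(U)|<\tau].$$
If $\|p\|_\infty\le1$, the term $d\log(dL/\epsilon)$ may be omitted.

*Proof.* Put $\theta=\epsilon\tau$ and define
$$f_y=\frac{py}{p^2+y^2},\qquad h=\frac{\theta^2}{p^2+\theta^2},\qquad
g=\frac2\pi\int_{\epsilon\theta}^{1/\epsilon}f_y\,\frac{dy}y.$$

Where $p\ne0$, extending the integral to $(0,\infty)$ gives $\operatorname{sgn}p$. The omitted upper part contributes at most $\epsilon|p|$, and the lower part at most $\min(1,\epsilon\theta/|p|)$. Since $h\ge1/2$ when $|p|\le\theta$, we have everywhere, including at zeros of $p$,
$$|\operatorname{sgn}p-g|\le\epsilon|p|+\epsilon+2h.\tag{3}$$

For $q=p^2+y^2$, hypercontractivity gives $\|q\|_2\|1/q\|_\infty\le1+3^d/y^2$. If $\|p\|_\infty\le1$, then also $\|q\|_\infty\|1/q\|_\infty\le1+1/y^2$.

So Lemma 6 applies, with degree $2d$ and $\eta=\epsilon/L$, to $h$ and to every $f_y$ in the integral. The range of integration has $\int dy/y\le3L$. Therefore $\Delta(g)\le6\epsilon$ and $\Delta(h)\le2\epsilon$.

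Also $\mathbb E|p|\le1$ under both distributions, because the second moments agree. Finally, $\mathbb Eh(U)\le\epsilon^2+\Pr[|p(U)|<\tau]$. Take expectations in (3) under $X$ and $U$. ∎

**Proof of Theorem 1.** The polynomial $(2p+1)/(2W+1)$ has the same sign as $p$. Its absolute value lies between $\tau=1/(2W+1)$ and $1$. Apply Proposition 7 and rescale $\epsilon$ by a constant. ∎

**Proof of Corollary 2.** We use the standard probabilistic polynomial for OR (Beigel–Reingold–Spielman; Tarui; Aspnes–Beigel–Furst–Rudich). For an OR of at most $s$ bits $g_i$, there are $b=O(\log(2s)\log(1/\delta))$ random sets $S_j$ such that
$$1-\prod_{j=1}^b\Big(1-\sum_{i\in S_j}g_i\Big)$$
equals the OR with probability at least $1-\delta$ on each fixed input.

Take $\delta=c\epsilon/s^2$ and substitute at every gate, handling AND and NOT by complementation. By averaging, some fixed choice of sets makes all gates correct except with probability $\epsilon/8$, under each of $X$ and $U$.

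Substituting into the top sum gives an integer polynomial $p$. Induction on depth shows that its degree is at most $b^h$ and that $\log(1+\|p\|_\infty)\le(Cb)^h\log(2s)$. Apply Theorem 1 with error $\epsilon/2$. ∎

## 4. Arbitrary real weights

We show that, after querying few variables, $|p|$ is rarely tiny compared with the norm of the restricted polynomial. Proposition 7 then applies.

Write $\operatorname{Var}_B f$ for the variance over the coordinates in $B$, with the other coordinates fixed.

**Lemma 8.** Let $f=a/q$, where $a,q$ have degree at most $d$, $q$ is nowhere zero, and $|f|\le1$. For disjoint sets $B_1,\dots,B_m$,
$$\sum_i\mathbb E\operatorname{Var}_{B_i}f\le12d\sqrt m.$$

*Proof.* Let $g=\psi f$, with $\psi$ from Lemma 5. Then $\|f-g\|_2^2\le2\gamma d$. Subtracting $\|g\|_2^2$ from (1) gives
$$\frac{\gamma^2}2\sum_T|T|\,\hat g(T)^2\le\mathbb E[\psi(1-\psi)f^2]\le2\gamma d.$$
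Consequently,
$$\sum_i\mathbb E\operatorname{Var}_{B_i}f\le\sum_T\min(|T|,m)\hat f(T)^2\le\frac{8d}\gamma+4m\gamma d.$$
Take $\gamma=m^{-1/2}$. ∎

**Lemma 9.** Let $g$ have degree at most $j$, where $1\le j\le d$. For an integer $m\ge1$, define $\sigma\ge0$ by
$$\sigma^2=\min_{|S|\le2md^2}\ \sum_{|T|=j,\ T\cap S=\emptyset}\hat g(T)^2.$$
Then $\Pr\big[|g|<\sigma/(12m^d)\big]\le Cd\,9^d/\sqrt m$.

*Proof.* Assume $\sigma>0$.

*Step 1: a spread-out distribution on monomials.* Choose weights $\nu(T)$ on the $j$-sets, of maximum total mass $|\nu|$, subject to
$$0\le\nu(T)\le\hat g(T)^2,\qquad \sum_{T\ni i}\nu(T)\le\frac{\sigma^2}{2md}\quad\text{for each }i.$$
Let $S$ be the set of coordinates whose constraint is tight. If $|\nu|<\sigma^2$, then $|S|\le2md^2$. Maximality forces $\nu(T)=\hat g(T)^2$ for all $T$ disjoint from $S$, so $|\nu|\ge\sigma^2$, a contradiction.

Hence $\pi=\nu/|\nu|$ satisfies $\hat g(T)^2\ge\sigma^2\pi(T)$. Moreover, each coordinate belongs to a $\pi$-random set with probability at most $1/(2md)$.

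*Step 2: many substantial blocks.* Independent samples $T_1,\dots,T_m$ from $\pi$ are pairwise disjoint with probability at least $2^{-m}$. Assign the coordinates independently and uniformly to blocks $B_1,\dots,B_m$. Then
$$\mathbb E\prod_i\pi\{T:T\subseteq B_i\}=\Pr[T_i\subseteq B_i\text{ for all }i]\ge(2m^d)^{-m}.$$
Fix a partition for which the product is at least this large. Each factor is at most $1$, so at least $m/2$ factors are at least $(2m^d)^{-2}$. Call those blocks good.

*Step 3: variance.* Fix all variables outside a good block $B$. The degree-$j$ coefficients inside $B$ are unchanged, so the restriction of $g$ has $L^2$ norm at least $\sigma/(2m^d)$.

Put $y=\sigma/(12m^d)$. By hypercontractivity and Paley–Zygmund, $|g|\ge3y$ with conditional probability at least $c9^{-d}$.

The function $f=y^2/(g^2+y^2)$ is at most $1/10$ on that event, and is at least $1/2$ when $|g|<y$. Therefore
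$$\mathbb E\operatorname{Var}_Bf\ge c9^{-d}\Pr[|g|<y].$$
Sum over the good blocks and apply Lemma 8. ∎

**Proof of Theorem 3.** Put $\delta=\epsilon/(d+1)$. Choose $m=2^{O(d)}\epsilon^{-2}$ so that the bound in Lemma 9 is at most $\delta$. Let $\Lambda=25m^d\delta^{-1/2}$.

Build a decision tree in stages $j=d,d-1,\dots,0$. At stage $j$, let $P$ be the current restriction of $p$. Write $P=g+P_{>j}$, where $g$ is the part of degree at most $j$.

For $j\ge1$, query a set $S$ attaining the minimum $\sigma$ of Lemma 9 for $g$. For $j=0$, take $S=\emptyset$ and $\sigma=|g|$. A prime denotes restriction to the queried values.

For uniform $x$, conditional on the earlier stages, each of the following fails with probability at most $\delta$:
$$\sigma\le12m^d|g(x)|,\qquad |P_{>j}(x)|\le\delta^{-1/2}\|P_{>j}\|_2,\qquad \|(P_{>j})'\|_2\le\delta^{-1/2}\|P_{>j}\|_2.$$
The first is Lemma 9, and the others are Markov's inequality. When all three hold,
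$$\|(P')_{\ge j}\|_2\le\sigma+\|(P_{>j})'\|_2\le\Lambda\max\{|p(x)|,\|P_{>j}\|_2\}.$$

Initially $P_{>d}=0$. Thus, except with probability $3\epsilon$, the polynomial at the final leaf satisfies
$$|p(x)|\ge\tau\|p_{\rm leaf}\|_2,\qquad\tau=\Lambda^{-(d+1)}.$$

The tree has depth at most $D=2md^3$. Each leaf has the same probability under $X$ and $U$. Conditional on a leaf, the remaining coordinates of $X$ are $(k-D)$-wise independent.

Apply Proposition 7 to each nonzero leaf polynomial, normalized in $L^2$. Zero leaf polynomials contribute no error. Here $L=O(d^2(d+\log(1/\epsilon)))$, so it suffices that
$$k\ge D+Cd^8(d+\log(1/\epsilon))^3\epsilon^{-2}.$$
Averaging over leaves gives error $O(\epsilon)$. Rescale $\epsilon$. ∎

## 5. The Gaussian theorem

Here we divide by a sum of squares of all derivatives of $p$. For vectors and tensors, $|\cdot|$ is the Euclidean norm of the full array of entries.

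### 5.1 A slowly varying denominator

**Lemma 10.** For a vector-valued polynomial $F$ of degree at most $d$, and $\lambda>0$,
$$\Pr\big[|\nabla F(G)|>\lambda|F(G)|\big]\le Cd/\lambda.$$

*Proof.* We first prove the classical weak-type bound
$$\Pr_\theta\big[|T'(\theta)|>\lambda|T(\theta)|\big]\le Cd/\lambda\tag{4}$$
for a trigonometric polynomial $T$ of degree at most $d$ and uniform $\theta$.

Assume $T\not\equiv0$. Write $T=z^{-d}P(z)$, with $z=e^{i\theta}$ and $\deg P\le2d$. Logarithmic differentiation gives $|T'/T|\le d+|H_1|+|H_2|$, where, summing over the roots of $P$,
$$H_1(z)=\sum_{|a|\le1}\frac1{1-\bar az},\qquad H_2(z)=\sum_{|a|>1}\frac1{1-z/a}.$$
Each $H_i$ has nonnegative real part in the unit disc, and $0\le H_i(0)\le2d$. So $\operatorname{Re}\frac{H_i}{H_i+\lambda}$ is bounded, harmonic and nonnegative. It is at least $1/2$ where $|H_i|\ge\lambda$. The mean value property gives $\Pr[|H_i|\ge\lambda]\le4d/\lambda$, which implies (4).

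Now let $G',Z$ be further independent standard Gaussian vectors. Apply (4) to
$$T(\theta)=\langle Z,F(G\cos\theta+G'\sin\theta)\rangle.$$
The law of $(T(\theta),T'(\theta))$ does not depend on $\theta$. Hence
$$\Pr\big[|\langle Z,\nabla F(G)G'\rangle|>\lambda|\langle Z,F(G)\rangle|\big]\le Cd/\lambda.\tag{5}$$

Condition on $G$. The bilinear form on the left has second moment $|\nabla F|^2$ and fourth moment at most $9|\nabla F|^4$. Its absolute value is therefore at least $|\nabla F|/2$ with probability at least $1/16$. Also, $|\langle Z,F\rangle|>6|F|$ has probability at most $1/36$.

Thus, if $|\nabla F|>12\lambda|F|$, the event in (5) has conditional probability at least $1/16-1/36$. The lemma follows. ∎

Fix a nonzero $p$ of degree at most $d$ and a parameter $t\ge d$. Define
$$F=(t^{-j}\nabla^jp)_{j=0}^d,\qquad Q=|F|^2,\qquad\eta=\mathbb E[1-p^2/Q].$$
The polynomial $Q$ is bounded below by a positive constant, because the highest nonzero derivative of $p$ is constant.

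By construction, $|\nabla F|^2=t^2(Q-p^2)$. In particular, $|\nabla F|/|F|\le t$. Applying Lemma 10 to $F$ itself gives
$$\eta=t^{-2}\,\mathbb E\frac{|\nabla F|^2}{|F|^2}\le t^{-2}\int_0^t2\lambda\,\frac{Cd}\lambda\,d\lambda\le\frac{Cd}t,
\qquad \mathbb E\frac{|\nabla Q|^2}{Q^2}\le4t^2\eta.\tag{6}$$

Similarly, $|\nabla^mF|\le t^m|F|$ for every $m$. Taylor's formula therefore gives
$$|F(x+z)|\le A(|z|)\,|F(x)|,\qquad A(s):=\sum_{m=0}^d\frac{(ts)^m}{m!}.\tag{7}$$

### 5.2 Weighted polynomial approximation

Call $w>0$ *admissible* if $w(x+z)\le A(|z|)^7w(x)$ for all $x,z$. By (7), every nonzero polynomial in $|F|$ of degree at most $7$ with nonnegative coefficients is admissible.

**Lemma 11.** There is a linear operator $J$, whose values are polynomials of degree at most $D=Ct^2\log^2(2d)$, such that
$$\|w(u-Ju)\|_2\le\frac Ct\|w\nabla u\|_2$$
for every admissible $w$ and every smooth bounded $u$ with bounded gradient.

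*Proof.* The weights $\min(w,M)$ are also admissible. By monotone convergence, we may assume that $w$ is bounded, and hence Lipschitz.

Let $N=-\sum_i\partial_i^2+x\cdot\nabla$. It has eigenvalue $j$ on Hermite polynomials of degree $j$, and $\mathbb E[fNg]=\mathbb E[\nabla f\cdot\nabla g]$. Put $v(s)=\cos(s\sqrt N)u$, so that $\ddot v=-Nv$. We claim that, for $s\ge0$,
$$\|w\dot v(s)\|_2\le A(s)^7\|w\nabla u\|_2.\tag{8}$$

Polynomials are dense in the Gaussian Sobolev space $H^1$, and both sides of (8) are continuous in that norm. So it suffices to treat polynomial $u$.

For $0\le\rho\le s$, set $h(\rho,x)=\max_{|z|\le s-\rho}w(x+z)^2$. This function is bounded and Lipschitz. It satisfies $h(\rho+\delta,x+z)\le h(\rho,x)$ whenever $|z|\le\delta$, so $\partial_\rho h\le-|\nabla h|$ almost everywhere. Integration by parts gives
$$\frac d{d\rho}\mathbb E\big[h(\dot v^2+|\nabla v|^2)\big]
=\mathbb E\big[\partial_\rho h\,(\dot v^2+|\nabla v|^2)-2\dot v\,\nabla h\cdot\nabla v\big]\le0.$$
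Since $\dot v(0)=0$, $h(s,\cdot)=w^2$ and $h(0,\cdot)\le A(s)^{14}w^2$, this proves (8). Integrating (8), and using that $v$ is even in $s$, gives
$$\|w(u-v(s))\|_2\le|s|A(|s|)^7\|w\nabla u\|_2.\tag{9}$$

Define
$$\varphi(s)=\prod_{j=1}^d\frac{\sin(2ts/j)}{2ts/j},\qquad
\kappa=\frac{\varphi^{10}}{\int\varphi^{10}},\qquad Ju=\int_{\mathbb R}\kappa(s)v(s)\,ds.$$
The Fourier transform of $\kappa$ is supported in $[-K,K]$, where $K=20t\sum_{j\le d}1/j$. Thus $J=\hat\kappa(\sqrt N)$ kills all Hermite components of degree above $K^2$.

For each $0\le m\le d$, bounding the first $m$ factors gives $|\varphi(s)|\le m!/(2t|s|)^m$. Hence
$$|\varphi(s)|A(|s|)\le\sum_{m=0}^d2^{-m}\le2.$$
Also $\int\varphi^{10}\ge c/t$, because $\sum j^{-2}$ converges. Therefore
$$\int|s|A(|s|)^7\kappa(s)\,ds\le Ct\int|s|\min\{1,(t|s|)^{-3}\}\,ds\le C/t.$$
Average (9) against $\kappa$. ∎

### 5.3 Proof of Theorem 4

The case $p=0$ is trivial. Otherwise use the notation above, and assume that $X$ matches moments up to degree $2D+14d$.

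For $y\ge0$, define the polynomials
$$q_y=(Q+y^2)^3,\qquad e_y=1-q_yJ(1/q_y)=q_y\,(I-J)(1/q_y).$$
Lemma 11 with $w=q_0$, together with (6), gives
$$\mathbb Ee_0^2\le C\eta.\tag{10}$$

For $y>0$, write $\xi=Q/y^2$. We claim that
$$\int_0^\infty\mathbb E\big[\xi(e_y-e_0)^2\big]\frac{dy}y\le C\eta.\tag{11}$$
To prove this, decompose
$$e_y-e_0=(q_y-q_0)\,(I-J)(1/q_y)+q_0\,(I-J)(1/q_y-1/q_0).$$
The weights $\sqrt\xi\,(q_y-q_0)$ and $\sqrt\xi\,q_0$ are admissible. Direct differentiation gives
$$\sqrt\xi\,(q_y-q_0)\,|\nabla(1/q_y)|\le\frac{9\sqrt\xi}{1+\xi}\frac{|\nabla Q|}Q$$
and
$$\sqrt\xi\,q_0\,|\nabla(1/q_y-1/q_0)|
=3\sqrt\xi\Big(1-\frac{\xi^4}{(1+\xi)^4}\Big)\frac{|\nabla Q|}Q
\le\frac{12\sqrt\xi}{1+\xi}\frac{|\nabla Q|}Q.$$
By Lemma 11,
$$\mathbb E\big[\xi(e_y-e_0)^2\big]\le\frac C{t^2}\,\mathbb E\Big[\frac{\xi}{(1+\xi)^2}\frac{|\nabla Q|^2}{Q^2}\Big].$$
At every point, $\int_0^\infty\xi(1+\xi)^{-2}\,dy/y=1/2$. So (6) implies (11).

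The functions inside the expectations in (10) and (11) are polynomials in $x$ of degree at most $2D+14d$. **Both estimates therefore also hold under $X$.**

Now put $f_y=pQy^3/q_y$. Since $\int_0^\infty u^2(1+u^2)^{-3}du=\pi/16$,
$$\int_0^\infty f_y\frac{dy}y=\frac\pi{16}\frac p{\sqrt Q},\qquad
\int_0^\infty|f_y|\frac{dy}y\le\frac\pi{16},\qquad
|f_y|\le\frac{\xi^{3/2}}{(1+\xi)^3}\le\xi.$$

The function
$$f_y(1-e_y^2)=pQy^3\,J(1/q_y)\,(1+e_y)$$
is a polynomial of degree at most $2D+9d$. It has the same expectation under $X$ and $G$. The remainder satisfies
$$|f_y|e_y^2\le2|f_y|e_0^2+2\xi(e_y-e_0)^2.$$
Integrate against $dy/y$ and apply (10) and (11) under both distributions. This gives
$$\Delta(p/\sqrt Q)\le C\eta.$$

Likewise, $(p^2/Q)(1-e_0^2)$ is a polynomial of degree at most $2D+10d$, and $0\le p^2/Q\le1$. So (10) gives $\Delta(p^2/Q)\le C\eta$. In particular, $1-p^2/Q$ has expectation at most $C\eta$ under both distributions.

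Finally,
$$\Big|\operatorname{sgn}p-\frac p{\sqrt Q}\Big|=1-\frac{|p|}{\sqrt Q}\le1-\frac{p^2}Q.$$
Hence $\Delta(\operatorname{sgn}p)\le C\eta\le Cd/t$. Taking $t$ to be a sufficiently large constant multiple of $d/\epsilon$ proves the theorem. ∎

## 6. Lower bounds

For completeness, we recall the standard examples. Since
$$\operatorname{sgn}p+\operatorname{sgn}(-p)=2\cdot\mathbf 1[p=0],$$
it suffices to find $p$ whose probability of vanishing differs under the two distributions.

**The cube.** Take $n=k+1$ and let $X$ be uniform subject to $\prod_iX_i=1$. This distribution is $k$-wise independent and misses every other Hamming layer. A degree-$d$ polynomial in $\sum_ix_i$ can vanish on exactly the $d$ heaviest missed layers, or on all of them if there are fewer. These layers have uniform measure $\Omega(\min(1,d/\sqrt k))$.

**Gaussian moments.** For $k\ge2$, let $X$ be the one-dimensional Gauss–Hermite quadrature distribution with $k$ nodes. It matches moments up to degree $2k-1$. It has $O(\sqrt k)$ nodes in $[-2,2]$, and these carry mass at least $3/4$. A nonzero polynomial of degree at most $d$ can vanish at the $d$ heaviest nodes. It then vanishes with probability $\Omega(\min(1,d/\sqrt k))$ under $X$, and with probability $0$ under $G$.

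Thus $k=\Omega(d^2/\epsilon^2)$ is necessary in both settings, for $\epsilon$ below an absolute constant. For every fixed degree, Theorem 3 is optimal up to a factor $\log^3(1/\epsilon)$. The number of moments in Theorem 4 is optimal in both parameters up to the factor $\log^2(2d)$.
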